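\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\BH}{\mathrm{BH}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\av}{\langle}{\rangle}

\title{Loewner's inequality for surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
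We prove that Loewner's systolic inequality holds on every closed orientable surface of positive genus. We also show that the sharp systolic inequalities for reversible Finsler tori hold in every genus at least three. The proof is based on averaging the metric over pairs of hyperbolic geodesic segments with common endpoints.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper compares the area of a closed surface $\Sigma$ with its \emph{systole} $\sys$, the least length of a non-contractible closed curve. The first result of this kind is due to Loewner (see \cite{Pu}): every Riemannian torus satisfies
\begin{equation}\label{e.Loewner}
\area\ \ge\ \frac{\sqrt3}{2}\,\sys^2 ,
\end{equation}
with equality for the flat hexagonal torus. A Riemannian surface satisfying \eqref{e.Loewner} is called \emph{Loewner}. Gromov proved that all surfaces of large genus are Loewner \cite{Gromov}, and it is a long-standing question whether this holds for all orientable surfaces of positive genus, see \cite{KS05,KS06,KS24,LS}. To our knowledge the question was open in each genus $3\le g\le 17$. Our first result answers it.

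\begin{thm}\label{thmA}
Every Riemannian metric on a closed orientable surface of genus $g\ge1$ is Loewner. Moreover, every Riemannian metric on a closed surface $\Sigma$ with $\chi(\Sigma)\le-4$, orientable or not, satisfies
\[
\area\ \ge\ 0.87\,\sys^2 .
\]
\end{thm}

The second statement is the new one. Since $\sqrt3/2=0.8660\ldots$, it implies the first in genus $g\geq3$. The case of genus two is a theorem of Katz--Sabourau \cite{KS06}.

The same question can be asked for Finsler metrics, which we always assume to be continuous and reversible. For these there are two standard notions of area, the Holmes--Thompson area $\area_\HT$ and the Busemann--Hausdorff area $\area_\BH$. On the torus the sharp inequalities are $\area_\HT\ge\frac2\pi\sys^2$, by Sabourau \cite{Sab}, and $\area_\BH\ge\frac\pi4\sys^2$, by Balacheff--Gil Moreno de Mora Sard\`a \cite{BG}. Both persist in higher genus:

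\begin{thm}\label{thmB}
Every Finsler metric on a closed surface $\Sigma$ with $\chi(\Sigma)\le-4$ satisfies
\[
\area_\HT>\frac2\pi\,\sys^2\qquad\text{and}\qquad\area_\BH>\frac\pi4\,\sys^2 .
\]
\end{thm}

Our argument shares features with the construction by Pozzetti--Shi of Liouville currents for Finsler metrics on $1/n$-translation surfaces \cite{PS}. They measure all compatible norms along the geodesics of one auxiliary non-positively curved metric, so that length becomes linear in the norm. They then write each norm as an integral of transverse measures of linear foliations, with weights read off the boundary of the dual unit ball. We apply this decomposition to an arbitrary Finsler metric. The weights now vary from point to point, and they single out a conformal structure, whose hyperbolic metric is our auxiliary metric. Its geodesics no longer minimize the Finsler length, but to bound the systole we only need upper bounds on lengths.

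We call a hyperbolic geodesic segment of length at most $R$ \emph{paired} if there is a second such segment with the same endpoints. The two segments form a non-contractible loop, so the average length of the paired segments in the given metric is at least $\sys/2$. Together with the invariance of the Liouville measure, this already gives an explicit bound in every genus.

\begin{thm}\label{thmC}
Let $\Sigma$ be a closed surface with $\chi=\chi(\Sigma)<0$, and let $R>0$ satisfy $\sinh R\ge(1+\abs\chi)R$. Then every Riemannian metric on $\Sigma$ satisfies
\[
\area\ \ge\ \frac{\pi\abs\chi}{2R^2}\,\sys^2 .
\]
For Finsler metrics the same inequality holds with $\frac4\pi\area_\HT$ or $\frac{32}{\pi^3}\area_\BH$ on the left.
\end{thm}

Theorem \ref{thmC} gives \eqref{e.Loewner} for $g\ge8$. In lower genus we need to know that the paired segments are spread fairly evenly over the surface. We prove that their density is bounded below at \emph{every} point, uniformly over moduli space (Proposition \ref{p.density}). The reason is that a segment which comes close enough to the boundary of a Dirichlet domain centered at one of its points is paired, while all Dirichlet domains have the same area $2\pi\abs\chi$.

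Our estimates do not reach the torus constants when $-3\le\chi\le-1$. Thus we do not decide \eqref{e.Loewner} for the three non-orientable surfaces in this range, and Theorem \ref{thmB} does not cover genus two.

\subsection*{Comparison with other results}
Gromov proved that $\area\ge\frac34\sys^2$ for all closed aspherical Riemannian surfaces, and his estimates give \eqref{e.Loewner} for $g>50$ \cite{Gromov}. Katz--Sabourau lowered the threshold to $g\ge20$ using Katok's entropy inequality \cite{KS05}, and Li--Su lowered it to $g\ge18$ \cite{LS}. Katz--Sabourau also proved \eqref{e.Loewner} for hyperelliptic conformal classes \cite{KS06} and for non-positively curved metrics \cite{KS24}. As $g\to\infty$ one can take $R\sim\log g$ in Theorem \ref{thmC}, which recovers the bound $\sys^2/\area\le(1+o(1))\log^2 g/(\pi g)$ of \cite{KS05}.

Averaging a conformal factor over a family of curves and applying the Cauchy--Schwarz inequality is Loewner's own method, developed in \cite{Pu,Bavard}. Averaging over the hyperbolic geodesic flow is the idea behind Katok's inequality \cite{Katok}. The integral representation of planar norms is classical convex geometry, and the conformal structure we choose is Petty's position of minimal perimeter \cite{Petty}. What we add is the family of paired segments and the estimates on its density.

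\subsection*{Structure of the paper}
In Section \ref{sec:norms} we associate a hyperbolic metric to a Finsler metric. In Section \ref{sec:paired} we introduce paired segments and prove Theorem \ref{thmC}. In Section \ref{sec:cut} we estimate the distribution of paired segments by means of cut times. In Section \ref{sec:proofs} we prove Theorems \ref{thmA} and \ref{thmB}.

\section{Finsler metrics and balanced conformal structures}\label{sec:norms}
In this section we decompose norms on $\R^2$ into transverse measures (Section \ref{s.plane}), and use the decomposition to choose a hyperbolic metric (Section \ref{s.hyp}). A reader interested only in Riemannian metrics needs just the notation of Section \ref{s.hyp}.

\subsection{Balanced norms on $\R^2$}\label{s.plane}
All norms are symmetric. We say that a norm is \emph{regular} if its unit sphere is smooth and has positive curvature. Let $\norm\cdot$ be a regular norm on the Euclidean plane, with unit ball $K$ and dual unit ball $K^*$. The function $w(\theta)=\norm{(\cos\theta,\sin\theta)}$ is the support function of $K^*$. We consider the positive measure
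\[
d\nu=\tfrac14(w+w'')\,d\theta\qquad\text{on }\R/2\pi\mathbb Z .
\]
It is a quarter of the arc length of $\partial K^*$, parametrized by the normal direction. Since $w$ is $\pi$-periodic and $\abs{\sin}''+\abs{\sin}=2\delta_0+2\delta_\pi$, we have
\begin{equation}\label{e.decomposition}
w(\theta)=\int\abs{\sin(\theta-\alpha)}\,d\nu(\alpha).
\end{equation}
The integrand is the transverse measure of the foliation by lines of direction $\alpha$, so this is the smooth case of the decomposition in \cite[Section 6]{PS}. We denote by $\abs\nu$ the mass of $\nu$. The mean value of $w$ is then $\rho=2\abs\nu/\pi$.

\begin{defn}
An inner product is \emph{balanced} for a regular norm if, in orthonormal coordinates, $\int e^{2i\alpha}d\nu(\alpha)=0$.
\end{defn}

\begin{lemma}[compare \cite{Petty}]\label{l.balanced}
Every regular norm has a balanced inner product. It is unique up to scale, and its conformal class depends smoothly on the norm.
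\end{lemma}

\begin{proof}
The inner products on the dual plane with a given area element form a hyperbolic plane. Let $P$ be the function on this space given by the perimeter of $K^*$. It is smooth, and it is proper because $K^*$ has interior points. In suitable orthonormal coordinates, the length of a covector $\xi\neq0$ varies along a geodesic as
\[
n(s)=(e^{2s}\xi_1^2+e^{-2s}\xi_2^2)^{1/2}.
\]
From $(n^2)''=4n^2$ and $\abs{n'}\le n$ we get $n''\ge n$. Hence $P$ has positive definite Hessian and a unique critical point. This point depends smoothly on the norm by the implicit function theorem. The derivative of $P$ at $s=0$ is $-4\int\cos2\alpha\,d\nu(\alpha)$. Rotating the coordinates, we see that an inner product is critical exactly when it is balanced.
\end{proof}

A norm is close to a multiple of its balanced Euclidean norm. In the next statement $\abs K$ and $\abs{K^*}$ are Euclidean areas.

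\begin{prop}\label{p.norm}
If the Euclidean inner product is balanced, then
\begin{enumerate}
\item $\frac1{2\pi}\int(w-\rho)^2d\theta\le\varepsilon^2\rho^2$, where $\varepsilon^2=0.0115$;
\item $\abs{K^*}/\pi\ge\frac\pi4\rho^2$;
\item $\pi/\abs K\ge\frac{\pi^3}{32}\rho^2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have
\[
\abs{\sin\theta}=\frac2\pi\Big(1-2\sum_{n\ge1}\frac{\cos2n\theta}{4n^2-1}\Big).
\]
When this is inserted in \eqref{e.decomposition}, the term $n=1$ vanishes. By Parseval's identity the variance of $w/\rho$ is at most
\[
2\sum_{n\ge2}\frac1{(4n^2-1)^2}=\frac{\pi^2}8-\frac{11}9<0.0115 .
\]

(2) We have $w(\theta)\ge\int\sin^2(\theta-\alpha)\,d\nu(\alpha)=\abs\nu/2$. Therefore
\[
\abs{K^*}=\frac12\int w(w+w'')\,d\theta=2\int w\,d\nu\ge\abs\nu^2=\frac{\pi^2}4\rho^2 .
\]

(3) We use the following theorem of Ball \cite{Ball}, in the form given in \cite{LYZ}. If $\mu$ is an even measure on the unit circle with $\int e\otimes e\,d\mu(e)=\mathrm{Id}$, then the unit ball of the norm $x\mapsto\int\abs{x\cdot e}\,d\mu(e)$ has area at most $2$. The measure $2\nu/\abs\nu$, rotated by $\pi/2$, satisfies the assumption. Hence $\abs K\le8/\abs\nu^2=32/(\pi\rho)^2$.
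\end{proof}

\subsection{The auxiliary hyperbolic metric}\label{s.hyp}
From now on $\Sigma$ is a closed connected surface with
\[
\kappa:=-\chi(\Sigma)>0 .
\]
A \emph{Finsler metric} is a continuous function $F:T\Sigma\to\R$ that restricts to a norm on each tangent plane. In a chart, its Holmes--Thompson area has density $\abs{K_z^*}/\pi$ and its Busemann--Hausdorff area has density $\pi/\abs{K_z}$, where $K_z$ is the unit ball at $z$.

We say that $F$ is \emph{regular} if it is smooth off the zero section and all its norms are regular. Every Finsler metric is $(1+\delta)$-bi-Lipschitz to a regular one, for every $\delta>0$: approximate it in small charts by constant regular norms, and use a partition of unity. The systole and both areas converge under this approximation. So it suffices to prove non-strict inequalities between them for regular metrics.

Let $F$ be regular. Lemma \ref{l.balanced} gives a smooth conformal structure on $\Sigma$. Let $h$ be its metric of curvature $-1$, which has area $2\pi\kappa$. Geodesics, the unit tangent bundle $T^1\Sigma$ and the geodesic flow $g_t$ will always be those of $h$, whereas $\sys$ and the length $\ell_F$ refer to $F$.

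We write $\av\cdot$ for the average over $T^1\Sigma$ with respect to the Liouville probability measure $dv$. For a function on $\Sigma$ this is the average with respect to hyperbolic area. We write $\av\cdot_z$ for the average over the circle $T^1_z\Sigma$.

\begin{defn}
Let $\rho(z)=\av F_z$. The \emph{mean area} of $F$ is $A(F)=2\pi\kappa\av{\rho^2}$.
\end{defn}

If $F$ is Riemannian, then it is the metric $\rho^2h$, and $A(F)$ is its area. In general Proposition \ref{p.norm} gives
\begin{equation}\label{e.areas}
\area_\HT(F)\ge\frac\pi4A(F),\qquad\area_\BH(F)\ge\frac{\pi^3}{32}A(F).
\end{equation}

\section{Paired segments}\label{sec:paired}
In this section we define paired segments and bound the systole in terms of their density (Section \ref{s.segments}). We then deduce Theorem \ref{thmC} (Section \ref{s.thmC}).

\subsection{The space of segments}\label{s.segments}
We will use the functions
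\[
V(t)=\int_0^t\sinh r\,dr=\cosh t-1,\qquad I(t)=\int_0^tr\sinh r\,dr=t\cosh t-\sinh t .
\]
Fix $R>0$, and denote by $\gamma_v$ the geodesic with initial vector $v$. A \emph{segment} is a pair $(v,r)\in T^1\Sigma\times[0,R]$, which we identify with the path $\gamma_v|_{[0,r]}$. We endow the space of segments with the measure
\[
dm=\sinh r\,dr\,dv ,
\]
of total mass $V(R)$. For $r>0$, the map sending a segment to its ordered pair of endpoints is a local diffeomorphism to $\Sigma\times\Sigma$. By the formula for area in polar coordinates, $m$ is the pullback of the measure
\[
\overline m=\frac{\area_h\times\area_h}{4\pi^2\kappa},
\]
whose total mass is $\kappa$.

\begin{defn}
A segment is \emph{paired} if another segment has the same ordered pair of endpoints, and \emph{unpaired} otherwise. We denote by $\calP$ and $\calU$ the sets of paired and unpaired segments, and we put
\[
u=m(\calU),\qquad j=\int_\calU r\,dm .
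\]
The \emph{density} of paired segments is the function $\varphi:T^1\Sigma\to[0,1]$ given by
\[
\varphi(v)=\frac1{I(R)}\int_0^R\int_0^r\mathbf 1_\calP(g_{-a}v,r)\,da\,\sinh r\,dr .
\]
\end{defn}

The endpoint map is injective on $\calU$, so $u\le\kappa$. Since $dv$ is invariant under the geodesic flow, we also have
\begin{equation}\label{e.mean}
\av\varphi=1-\frac j{I(R)} .
\end{equation}

\begin{prop}\label{p.average}
We have $\frac12\big(V(R)-u\big)\sys\le I(R)\,\av{F\varphi}$.
\end{prop}

\begin{proof}
Suppose that exactly $N\ge2$ segments go from $x$ to $y$. Since $h$ is hyperbolic, no two of them are homotopic relative to the endpoints. Any two therefore form a non-contractible loop. As $F$ is reversible, their $F$-lengths add up to at least $\sys$. Summing over all pairs, we see that the total $F$-length of the $N$ segments is at least $N\sys/2$. Integration against $\overline m$ gives
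\[
\int_\calP\ell_F\,dm\ge\tfrac12\,m(\calP)\sys=\tfrac12\big(V(R)-u\big)\sys .
\]
On the other hand $\ell_F(v,r)=\int_0^rF(g_av)\,da$. By invariance of $dv$, the left hand side equals $I(R)\av{F\varphi}$.
\end{proof}

\subsection{A first estimate and the proof of Theorem \ref{thmC}}\label{s.thmC}
The bounds $u\le\kappa$ and $\varphi\le1$ are enough in large genus.

\begin{prop}\label{p.large}
If $\sinh R\ge(1+\kappa)R$, then $A(F)\ge\dfrac{\pi\kappa}{2R^2}\sys^2$.
\end{prop}

\begin{proof}
The assumption can be rewritten as $I(R)\le R\,(V(R)-\kappa)$. In particular $V(R)>\kappa$. By Proposition \ref{p.average},
\[
\sys\le2R\av F=2R\av\rho\le2R\,\av{\rho^2}^{1/2}=2R\sqrt{A(F)/(2\pi\kappa)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For Riemannian metrics this is Proposition \ref{p.large}. For Finsler metrics we combine that proposition with \eqref{e.areas} and approximate by regular metrics.
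\end{proof}

\section{Cut times and the distribution of paired segments}\label{sec:cut}
In this section we give a criterion for a segment to be paired (Section \ref{s.criterion}). We use it to bound the density from below at every point (Section \ref{s.density}), and to control the unpaired segments (Section \ref{s.unpaired}). We write $x_+=\max\{x,0\}$.

\subsection{A criterion for being paired}\label{s.criterion}
The \emph{cut time} $c(v)$ of $v\in T^1_z\Sigma$ is the largest $c$ such that $\gamma_v|_{[0,c]}$ minimizes hyperbolic length among all paths in $\Sigma$ with the same endpoints. On $T_z^1\Sigma$ it is the radial function of the Dirichlet domain centered at a lift of $z$. This domain has area $2\pi\kappa$, so
\begin{equation}\label{e.Dirichlet}
\av{V(c)}_z=\kappa\qquad\text{for every }z\in\Sigma .
\end{equation}

\begin{defn}
The \emph{threshold} of $v\in T^1\Sigma$ is $t(v)=\min\{R,\,(2c(v)-R)_+\}$.
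\end{defn}

Note that $t(v)\le c(v)$.

\begin{lemma}\label{l.criterion}
Let $a,b\ge0$ with $a+b\le R$. If $b-a>t(v)$ or $a-b>t(-v)$, then the segment $\gamma_v|_{[-a,b]}$ is paired. In particular every unpaired segment $(v,r)$ satisfies $r\le t(v)$.
\end{lemma}

\begin{proof}
Reversing the orientation exchanges the two assumptions, so we may suppose that $b-a>t(v)$. Then $t(v)<R$, and hence $b-a>2c-R$, where $c=c(v)$.

At time $c$ the lift of $\gamma_v$ reaches the boundary of the Dirichlet domain. So there is a second geodesic $\eta$ of length $c$ from $\gamma_v(0)$ to $\gamma_v(c)$, which is not homotopic to $\gamma_v|_{[0,c]}$ relative to the endpoints. Consider the path that follows $\gamma_v$ from time $-a$ to time $0$, then follows $\eta$, and then follows $\gamma_v$, forwards or backwards, from time $c$ to time $b$. It is not homotopic to $\gamma_v|_{[-a,b]}$, and its hyperbolic length is
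\[
a+c+\abs{b-c}=\max\{a+b,\ 2c-(b-a)\}\le R .
\]
Its geodesic representative is the required second segment. The last statement is the case $a=0$.
\end{proof}

\subsection{A lower bound at every point}\label{s.density}
We denote by
\[
X(z)=\av\varphi_z\in[0,1]
\]
the density of paired segments at the point $z$, averaged over all directions.

\begin{prop}\label{p.density}
Suppose that $\sigma>0$ and $T\le R$ satisfy
\[
\frac{2\kappa}{\sinh\sigma}+\Big(2\sigma-R-2\tanh\frac\sigma2\Big)_+\le T .
\]
Then for every $z\in\Sigma$
\[
X(z)\ge1-\frac{T\cosh R-\sinh T}{I(R)} .
\]
\end{prop}

\begin{proof}
We first show that $\av t_z\le T$. Since $V$ is convex and $V(\sigma)/\sinh\sigma=\tanh(\sigma/2)$, every $c\ge0$ satisfies
\[
c\le\sigma+\frac{V(c)-V(\sigma)}{\sinh\sigma}=\frac{V(c)}{\sinh\sigma}+\sigma-\tanh\frac\sigma2 .
\]
It follows that
\[
t(v)\le\frac{2V(c(v))}{\sinh\sigma}+\Big(2\sigma-R-2\tanh\frac\sigma2\Big)_+ ,
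\]
and \eqref{e.Dirichlet} gives the claim.

Now fix $v$ and $r\le R$. By Lemma \ref{l.criterion} with $b=r-a$, the segment $(g_{-a}v,r)$ is paired whenever
\[
0\le a<\frac{r-t(v)}2\qquad\text{or}\qquad\frac{r+t(-v)}2<a\le r .
\]
These two intervals are disjoint, and their lengths are $\frac12(r-t(v))_+$ and $\frac12(r-t(-v))_+$. The average of their total length over $v\in T^1_z\Sigma$ is $\av{(r-t)_+}_z$. By Jensen's inequality this is at least $(r-T)_+$. Therefore
\[
I(R)X(z)\ge\int_T^R(r-T)\sinh r\,dr=I(R)-T\cosh R+\sinh T .\qedhere
\]
\end{proof}

\subsection{The unpaired segments}\label{s.unpaired}
We begin with a rough bound on the total length of the unpaired segments.

\begin{lemma}\label{l.rough}
We have $\av X\ge1-\kappa/V(R)$.
\end{lemma}

\begin{proof}
The quotient $I(s)/V(s)$ is the mean of $r$ on $[0,s]$ for the weight $\sinh r$, so it increases with $s$. Since $t(v)\le R$ and $t(v)\le c(v)$, we get $I(t(v))\le V(c(v))\,I(R)/V(R)$. By Lemma \ref{l.criterion} and \eqref{e.Dirichlet},
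\[
j\le\av{I(t)}\le\kappa\,I(R)/V(R).
\]
The result follows from \eqref{e.mean}, because $\av X=\av\varphi$.
\end{proof}

Unpaired segments decrease both sides of Proposition \ref{p.average}: the left side through $u$, and the right side through $j$. We will therefore need to bound a linear combination of the two. Given $\beta>0$ and $\Lambda>\beta R$, we define for $s\in[0,R]$
\begin{equation}\label{e.Gq}
G(s)=\Lambda V(s)-\beta I(s),\qquad W(s)=V\Big(\frac{R+s}2\Big),\qquad q(s)=\frac{G'(s)}{W'(s)}=\frac{2(\Lambda-\beta s)\sinh s}{\sinh\frac{R+s}2}.
\end{equation}

\begin{prop}\label{p.unpaired}
Suppose that $\tau\in(0,R)$ satisfies $q'(\tau)<0$ and $G(\tau)\le q(\tau)W(\tau)$. Then
\[
\Lambda u-\beta j\le\kappa\,q(\tau).
\]
\end{prop}

\begin{proof}
The function $q$ is positive on $(0,R]$. Since $s\le(R+s)/2$, we have
\[
(\log q)''(s)=-\frac{\beta^2}{(\Lambda-\beta s)^2}-\frac1{\sinh^2s}+\frac1{4\sinh^2\frac{R+s}2}<0 .
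\]
So the set $\{q\ge q(\tau)\}$ is an interval, and its right endpoint is $\tau$ because $q'(\tau)<0$. The function $D=G-q(\tau)W$ has derivative $(q-q(\tau))W'$. It increases on this interval and decreases elsewhere, so its maximum on $[0,R]$ is attained at $0$ or at $\tau$. As $D(0)<0$ and $D(\tau)\le0$, we conclude that $D\le0$.

This implies that, for every $v$,
\[
G(t(v))\le q(\tau)\,V(c(v)).
\]
Indeed, the left side vanishes if $t(v)=0$, and otherwise $(R+t(v))/2\le c(v)$. Finally $\Lambda-\beta r$ is positive on $[0,R]$, so Lemma \ref{l.criterion} and \eqref{e.Dirichlet} give
\[
\Lambda u-\beta j=\int_\calU(\Lambda-\beta r)\,dm\le\av{G(t)}\le q(\tau)\av{V(c)}=\kappa\,q(\tau).\qedhere
\]
\end{proof}

\section{The systolic inequalities}\label{sec:proofs}
In this section we combine the estimates of Section \ref{sec:cut} into a systolic inequality depending on a few real parameters (Section \ref{s.admissible}). We then choose the parameters and prove the main theorems (Section \ref{s.final}).

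\subsection{Admissible parameters}\label{s.admissible}
We fix $\beta=0.825$, and keep the notation \eqref{e.Gq}.

\begin{defn}\label{d.admissible}
To positive numbers $k,R,\Lambda,\sigma,T,\tau$ we associate
\begin{align*}
B_1&=\frac{2k}{\sinh\sigma}+\Big(2\sigma-R-2\tanh\frac\sigma2\Big)_+,& B_2&=\frac{T\cosh R-\sinh T}{I(R)},\\
C_1&=\frac{G(\tau)}{W(\tau)},& C_2&=\frac{\Lambda V(R)-1.025\,I(R)}k .
\end{align*}
We say that $(k,R,\Lambda,\sigma,T,\tau)$ is \emph{admissible} if
\begin{enumerate}
\item $k\le0.45\,V(R)$;
\item $B_1\le T\le R$ and $B_2\le0.68$;
\item $2\le\tau<R$ and $\beta R<\Lambda\le\beta\tau+1$;
\item $C_1\le q(\tau)\le C_2$.
\end{enumerate}
\end{defn}

\begin{prop}\label{p.main}
Let $(k,R,\Lambda,\sigma,T,\tau)$ be admissible and assume that $\kappa\le k$. If $F$ is Riemannian, then
\[
A(F)\ge\frac{\pi\kappa}{2\Lambda^2}\sys^2 .
\]
If $F$ is any regular Finsler metric, the same inequality holds with $1.08\,A(F)$ on the left.
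\end{prop}

\begin{proof}
We use segments of length at most $R$. By condition (2) and Proposition \ref{p.density} we have $0.32\le X\le1$ everywhere. By condition (1) and Lemma \ref{l.rough} we have $\av X\ge0.55$. Condition (1) also gives $V(R)-u\geq V(R)-\kappa>0$. Using \eqref{e.mean}, we put
\[
Q=1.32\av X-0.32=1-1.32\,\frac j{I(R)} .
\]
We claim that
\begin{equation}\label{e.Q}
I(R)\sqrt Q\le\Lambda\big(V(R)-u\big).
\end{equation}
Condition (3) gives
\[
(\log q)'(\tau)=-\frac\beta{\Lambda-\beta\tau}+\coth\tau-\frac12\coth\frac{R+\tau}2\le-0.825+\coth2-\frac12<0 .
\]
So Proposition \ref{p.unpaired} applies by condition (4), and it yields
\[
\Lambda u-\beta j\le k\,q(\tau)\le\Lambda V(R)-1.025\,I(R).
\]
Since $\sqrt Q\le(Q+0.64)/1.6$, we obtain
\[
I(R)\sqrt Q\le1.025\,I(R)-\beta j\le\Lambda\big(V(R)-u\big),
\]
which is \eqref{e.Q}. Combining it with Proposition \ref{p.average}, we get
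\begin{equation}\label{e.sys}
\sys^2\le4\Lambda^2\,\frac{\av{F\varphi}^2}Q .
\end{equation}
It remains to bound $\av{F\varphi}$, and we distinguish two cases.

\emph{Case 1: $F$ is Riemannian.} Then $F=\rho$ on $T^1\Sigma$, so $\av{F\varphi}=\av{\rho X}$. The inequality $(X-0.32)(1-X)\ge0$ says that $X^2\le1.32X-0.32$. Hence $\av{X^2}\le Q$, and by the Cauchy--Schwarz inequality
\[
\av{F\varphi}^2\le\av{\rho^2}\,Q=\frac{A(F)}{2\pi\kappa}\,Q .
\]
Together with \eqref{e.sys} this proves the first statement.

\emph{Case 2: $F$ is a regular Finsler metric.} Since $0\le\varphi\le1$, the variance of $\varphi$ on $T_z^1\Sigma$ is at most $X(1-X)$. By Proposition \ref{p.norm}(1), the variance of $F$ on $T_z^1\Sigma$ is at most $\varepsilon^2\rho^2$. Hence
\[
\av{F\varphi}_z\le\rho\,Y,\qquad\text{where } Y=X+\varepsilon\sqrt{X(1-X)} .
\]
Using $2\varepsilon X\sqrt{X(1-X)}\le2\varepsilon^2+\frac12X^3(1-X)$, we find
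\[
Y^2\le2\varepsilon^2+X-(1-X)\big(X-\tfrac12X^3-\varepsilon^2X\big).
\]
The last factor is concave in $X$ and exceeds $0.299$ at $X=0.32$ and at $X=1$. Thus $Y^2\le1.299X-0.276$. Since $\av X\ge0.55$, it follows that
\[
\av{Y^2}\le1.299\av X-0.276\le1.08\,\big(1.32\av X-0.32\big)=1.08\,Q .
\]
So $\av{F\varphi}^2\le1.08\av{\rho^2}Q$, and \eqref{e.sys} proves the second statement.
\end{proof}

\subsection{The proofs of Theorems \ref{thmA} and \ref{thmB}}\label{s.final}
Five choices of parameters cover the surfaces that Proposition \ref{p.large} does not reach.

\begin{lemma}\label{l.table}
Each row of the following table is admissible, and satisfies $\pi\kappa/(2\Lambda^2)>0.877$ for the listed values of $\kappa$.
\[
\begin{array}{c|cccccc}
\kappa&k&R&\Lambda&\sigma&T&\tau\\ \hline
4&4&3&2.676&2.32&1.59&2.575\\
5&5&3.3&2.95&2.5&1.66&2.8\\
6,7&7&3.6&3.27&2.8&1.94&3.15\\
8,9&9&3.9&3.6&3&2.09&3.4\\
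10,\ldots,13&13&4.3&4&3.3&2.37&3.8
\end{array}
\]
\end{lemma}

\begin{proof}
Condition (3) is immediate. Evaluating the functions in Definition \ref{d.admissible} and rounding to three decimals gives the following values, from which conditions (1), (2) and (4) can be read off.
\[
\begin{array}{c|cc|cc|ccc}
k&V(R)&I(R)&B_1&B_2&C_1&q(\tau)&C_2\\ \hline
4&9.068&20.185&1.588&0.677&0.888&0.890&0.894\\
5&12.575&31.259&1.656&0.640&0.949&0.995&1.011\\
7&17.313&47.641&1.938&0.674&1.041&1.071&1.112\\
9&23.711&71.683&2.086&0.665&1.133&1.238&1.321\\
13&35.857&121.641&2.363&0.675&1.219&1.347&1.442
\end{array}
\]
The margins are smallest in the first row, which is the case of genus three, so we give its intermediate values:
\begin{align*}
\cosh3&\approx10.0677,&\cosh2.575&\approx6.6037,&\cosh2.7875&\approx8.1510,\\
\sinh3&\approx10.0179,&\sinh2.575&\approx6.5276,&\sinh2.7875&\approx8.0894.
\end{align*}
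Here $G(\tau)\approx6.352$, $W(\tau)\approx7.151$, $2(\Lambda-\beta\tau)=1.10325$ and $kC_2\approx3.575$.

Finally, for the least $\kappa$ in each row, the values of $\pi\kappa/(2\Lambda^2)$ to four decimals are $0.8774$, $0.9025$, $0.8814$, $0.9696$ and $0.9817$.
\end{proof}

\begin{prop}\label{p.final}
Let $\kappa\ge4$. Then $A(F)\ge0.87\sys^2$ if $F$ is Riemannian, and $A(F)\ge0.812\sys^2$ if $F$ is any regular Finsler metric.
\end{prop}

\begin{proof}
For $\kappa\le13$ this follows from Proposition \ref{p.main} and Lemma \ref{l.table}, since $0.877/1.08>0.812$.

For $\kappa\ge14$ we apply Proposition \ref{p.large} with $R=\sqrt{1.8\,\kappa}$. Its assumption becomes
\[
\frac{\sinh R-R}{R^3}\ge\frac1{1.8}.
\]
The left side is a power series with non-negative coefficients, so it is enough to check the case $\kappa=14$. There $R\approx5.020$ and $\sinh R/R\approx15.08>1+\kappa$. We conclude that $A(F)\ge\frac\pi{3.6}\sys^2>0.87\sys^2$.
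\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The mean area of a Riemannian metric is its area, so the second statement follows from Proposition \ref{p.final}. It implies \eqref{e.Loewner} in genus $g\ge3$. For $g=1$, \eqref{e.Loewner} is Loewner's theorem. For $g=2$, it holds for every Riemannian metric by the theorem of Katz--Sabourau \cite{KS06}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{p.final} and \eqref{e.areas}, every regular Finsler metric satisfies
\[
\area_\HT\ge0.812\,\frac\pi4\,\sys^2\qquad\text{and}\qquad\area_\BH\ge0.812\,\frac{\pi^3}{32}\,\sys^2 .
\]
By approximation, so does every Finsler metric. Both claims follow, because $0.812>8/\pi^2=0.8105\ldots$
\end{proof}

\begin{rmk}
Theorem \ref{thmB} also applies to the singular Finsler metrics on $1/n$-translation surfaces given by the symmetric norms of \cite{PS}. Such a metric is bi-Lipschitz to a smooth one. It can therefore be replaced by a larger continuous Finsler metric near the cone points, at an arbitrarily small cost in area.
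\end{rmk}

\end{document}
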